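\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{LM}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{question}[thm]{Question}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Coind}{Coind}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\Lim}{lim}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\GG}{\mathfrak{G}}
\newcommand{\LHF}{{\scriptstyle\mathbf{LH}}\mathfrak{F}}
\numberwithin{equation}{section}

\begin{document}

\title[Gorenstein projective modules and multilateral groups]{Gorenstein projective modules, Gorenstein flat modules and multilateral groups}
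\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in ZFC, the least cardinality of a ring over which some Gorenstein projective module is not Gorenstein flat. It is $\aleph_\omega$, and it is attained by the integral group ring of the direct product of the first Grigorchuk group with an abelian $2$-group. We also show that the conjecture of Dembegioti and Talelli on cofibrant modules fails for every finitely generated multilateral or branch group, and for Thompson's group $\mathbf F$.
\end{abstract}
\maketitle

\section{Introduction}

Let $R$ be a ring. An acyclic complex $T$ of projective $R$-modules is \emph{totally acyclic} if $\Hom_R(T,Q)$ is acyclic for every projective module $Q$. The cokernels of the differentials of such complexes are the \emph{Gorenstein projective} modules. A module is \emph{Gorenstein flat} if it is a cokernel in an acyclic complex of flat modules that stays acyclic after tensoring with any injective right module. Projective modules are flat, and the Gorenstein version of this fact has been a basic problem of the theory since the work of Holm.

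\begin{question}[see \cite{holm,SS}]\label{holmq}
Is every Gorenstein projective module Gorenstein flat?
\end{question}

The answer is positive if $R$ is right coherent and its flat modules have finite projective dimension \cite{holm,CFH}. This covers the right coherent rings of cardinality less than $\aleph_\omega$. \v{S}aroch and \v{S}\v{t}ov\'i\v{c}ek prove an implication in the opposite direction over any ring: an acyclic complex of projectives that stays acyclic after tensoring with injectives is totally acyclic \cite{SS}. Stergiopoulou continues in that direction with $\aleph_m$-presented Gorenstein flat modules \cite{ster26}.

We also recall an announcement from 2026, by C.~Zhang, of a negative answer over a coherent ring built from a Boolean algebra. At least in its first form it assumed a strongly compact cardinal. We have not been able to consult that work or any sequel, and we claim no priority for the bare existence of a counterexample or for the use of a large Boolean algebra.

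For a group ring there is a more precise expectation. Let $k$ be a commutative ring and let $B(G,k)$ be the module of functions $G\to k$ with finite image. Benson calls a $kG$-module $M$ \emph{cofibrant} if $M\otimes_kB(G,k)$ is projective under the diagonal action \cite{benson}. Cofibrant $\Z G$-modules are both Gorenstein projective and Gorenstein flat, see \cite{DT,ster24}.

\begin{conj}[Dembegioti--Talelli, \cite{DT}]\label{dtconj}
For every group $G$, every Gorenstein projective $\Z G$-module is cofibrant.
\end{conj}

Dembegioti and Talelli prove this for the groups in Kropholler's class $\LHF$; see \cite{ET} for recent work on hierarchically defined groups. A counterexample to either problem of the form $\Z G$ therefore requires a group outside $\LHF$.

An infinite group is \emph{multilateral} if it is commensurable with its $m$th direct power for some $m\geq2$. The first Grigorchuk group $\GG$ is an example \cite[VIII]{harpe}. Gandini shows that finitely generated multilateral groups have infinite rational cohomological dimension, and uses this to place $\GG$ outside Kropholler's hierarchy \cite{gandini}. His method is to iterate the commensurability, to take an infinite geodesic in each of the commuting factors, and to use the product of these geodesics in place of a free abelian subgroup.

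We apply this method to cochains. Summation along rays splits the first coboundary map of an infinite finitely generated group, so each commuting factor pushes cohomology up by one degree. An endless supply of factors removes it altogether. We use this twice. The first use produces an acyclic complex of free modules that is not totally acyclic (Theorem \ref{ghost}). The second makes that complex totally acyclic, and refutes Conjecture \ref{dtconj} for every finitely generated multilateral or branch group and for Thompson's group $\mathbf F$ (Theorem \ref{dt}).

In the second step one can instead use a periodic abelian group $N$ of cardinality $\aleph_\omega$. This removes the cohomology but preserves the homology with injective coefficients. It follows that Question \ref{holmq} has a negative answer over $\Z[\GG\times N]$ (Theorem~\ref{counter}).

In the last section, which is independent of Gandini's method, we prove that no smaller example exists. Question \ref{holmq} has a positive answer over \emph{every} ring of cardinality less than $\aleph_\omega$, coherent or not (Theorem \ref{small}). No axioms beyond ZFC are used.

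\section{Background}

Rings have a unit, modules are left modules unless we say otherwise, and $\otimes$ means $\otimes_\Z$. We write $V^{(I)}$ for a direct sum of copies of $V$ indexed by $I$. Tensor products of complexes are totalised by direct sums. An acyclic complex of free abelian groups is contractible, so its tensor product with any complex is acyclic.

If $M$ is Gorenstein projective then $\Ext^1_R(M,Q)=0$ for all projective $Q$. If $M$ is Gorenstein flat then $\Tor_1^R(D,M)=0$ for all injective right modules $D$. These are the properties we shall contradict.

Dualising a presentation of a right module by finitely generated projectives, and taking the cokernel, gives its \emph{transpose}. Two transposes of the same module become isomorphic after adding finitely generated projectives \cite{AB}. By the Eilenberg swindle they become isomorphic after adding a free module of countably infinite rank.

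We need two standard facts about a well-ordered inverse system of complexes that has surjective transition maps and is continuous at limit ordinals.
\begin{enumerate}
\item[(L1)] If the first term and the kernels of the successive maps are acyclic, then the limit is acyclic (Eklof's lemma).
\item[(L2)] If the system is a sequence and its maps are zero on cohomology, then the limit is acyclic (the Milnor sequence).
\end{enumerate}

Let $X=(X_j)$ be an inverse system of abelian groups over a directed set $J$. It is \emph{pro-zero} if for each $i$ there is $j\geq i$ such that $X_j\to X_i$ is zero. The derived limit $\Lim^q_JX$ is $\Ext^q(\Z,X)$ in the category of inverse systems, where $\Z$ is the constant system. It is also the cohomology of the Roos complex, whose group of $q$-cochains is $\prod_{j_0\leq\dots\leq j_q}X_{j_0}$. We refer to \cite{jensen} for this and for the spectral sequences of derived limits used below.

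\begin{thm}[\cite{goblot,mitchell}]\label{goblot}
If $|J|\leq\aleph_n$, then $\Lim_J^qX=0$ for all $X$ and all $q>n+1$.
\end{thm}

\begin{thm}[\cite{emm}]\label{ml}
An inverse sequence $X$ of abelian groups satisfies the Mittag-Leffler condition if and only if $\Lim^1X^{(\omega)}=0$.
\end{thm}

A \emph{pp-formula} $\varphi$ consists of a finite homogeneous system of linear equations over $R$ and a set $S$ of its unknowns. For a module $V$, the subgroup $\varphi(V)\leq V^S$ is the projection of the group of solutions. A module is \emph{algebraically compact} if every finitely solvable system of linear equations in it, in any set of unknowns, is solvable.

\begin{thm}[{\cite[Chapter 7]{JL}}]\label{compact}
A module $U$ is algebraically compact if and only if every family of cosets of subgroups $\varphi(U)\leq U$ with the finite intersection property has non-empty intersection.
\end{thm}

\section{Multilateral groups, branch groups and acyclic complexes}

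In this section we construct the complexes from which our examples over group rings are made. We first isolate the property of multilateral groups that is needed.

\begin{definition}
A group $G$ \emph{splits indefinitely} if it has infinite finitely generated subgroups $A_v$, indexed by the finite words in $0$ and $1$, such that $A_\emptyset=G$ and, for each $v$, the groups $A_{v0}$ and $A_{v1}$ generate their direct product, which is a subgroup of finite index in $A_v$.
\end{definition}

\begin{LM}\label{splits}
Finitely generated multilateral groups and finitely generated branch groups split indefinitely.
\end{LM}

\begin{proof}
A subgroup $L$ of finite index in $B\times C$ contains $(L\cap B)\times(L\cap C)$ with finite index. It is therefore enough to place $G$ in a class of infinite finitely generated groups, closed under commensurability, in which each member is commensurable with a product of two members.

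If $G$ is commensurable with $G^m$ for some $m\geq2$, then $G^j$ is commensurable with $G^j\times G^{j(m-1)}$. So we take the groups commensurable with some $G^j$, $j\geq1$.

If $G$ is a branch group \cite{branch}, the rigid stabilisers of the vertices of a level are conjugate, and their direct product has finite index in $G$. Hence each of them is infinite and finitely generated, and contains with finite index the product of the rigid stabilisers of the children of its vertex. We take the groups commensurable with a non-empty finite direct product of rigid stabilisers.
\end{proof}

Let $A$ be an infinite group with a finite generating set $S$, and consider the map of left modules
$$\delta\colon\Z A\to(\Z A)^S,\qquad x\mapsto(x(s-1))_{s\in S}.$$

\begin{LM}\label{rays}
The map $\delta$ has a $\Z$-linear left inverse. So does $x\mapsto((s-1)x)_{s\in S}$.
\end{LM}

\begin{proof}
The map $\delta$ is the coboundary from finitely supported functions on the vertices of the Cayley graph to finitely supported functions on its edges. For each vertex $a$ choose an infinite simple path $\gamma_a$ that starts at $a$ and avoids as large a ball about the identity as possible.

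The graph is connected and locally finite, so all but finitely many vertices lie in infinite components of the complement of a given ball. Thus each edge lies on only finitely many $\gamma_a$. For a finitely supported function $c$ on the edges, let $(\rho c)(a)$ be minus the oriented sum of $c$ along $\gamma_a$. Then $\rho c$ has finite support, and $\rho\delta$ is the identity because the sums telescope. The second statement is symmetric.
\end{proof}

Put $L(A)=(\Z A)^S\oplus(\Z A)^{(\omega)}$, and let $M(A)$ be the cokernel of $(\delta,0)\colon\Z A\to L(A)$. By Lemma \ref{rays} it is a free abelian group.

\begin{LM}\label{step}
Let $A_0$ and $A_1$ be infinite finitely generated groups, and suppose that $B=A_0\times A_1$ has finite index in $A$. Then there is an exact sequence of $\Z B$-modules
$$0\to M(A)\to L(A_0)\otimes L(A_1)\to M(A_0)\otimes M(A_1)\to0.$$
\end{LM}

\begin{proof}
The maps $\Z A_i\to L(A_i)$ are $\Z$-split injections, so their tensor product gives an exact sequence
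\begin{multline*}
0\to\Z B\to\big(L(A_0)\otimes\Z A_1\big)\oplus\big(\Z A_0\otimes L(A_1)\big)\\
\to L(A_0)\otimes L(A_1)\to M(A_0)\otimes M(A_1)\to0.
\end{multline*}
The cokernel of the first map is $M(B)$, formed with the union of the two generating sets.

The cokernel of the map $\delta$ of $A$ is a transpose of the trivial right $\Z A$-module. Since $B$ has finite index, $\Hom_{\Z A}(-,\Z A)\cong\Hom_{\Z B}(-,\Z B)$, so this cokernel restricts to a transpose of the trivial right $\Z B$-module. Adding the free summand of infinite rank gives $M(A)\cong M(B)$ over $\Z B$.
\end{proof}

\begin{definition}
A \emph{ghost complex} for $G$ is an exact sequence
$$Y\colon\quad0\to Y^0\to Y^1\to Y^2\to\cdots$$
of countably generated free $\Z G$-modules such that $D\otimes_{\Z G}Y^0\to D\otimes_{\Z G}Y^1$ fails to be injective for every right module $D$ with a non-zero fixed element.
\end{definition}

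A ghost complex for a subgroup induces up to a ghost complex for the whole group.

\begin{thm}\label{ghost}
Every group $G$ that splits indefinitely has a ghost complex.
\end{thm}

\begin{proof}
Write $M_v=M(A_v)$ and $L_v=L(A_v)$. We first build a complex in which each differential is equivariant for some subgroup of finite index.

Let $\iota_v\colon M_v\to X_v^0=L_{v0}\otimes L_{v1}$ be the embedding of Lemma \ref{step}. Define cochain complexes $X_v$, for all $v$ at once and by recursion on the degree, by
$$X_v^{j+1}=\bigoplus_{a+b=j}X_{v0}^a\otimes X_{v1}^b\qquad(j\geq0).$$
The first differential is the composite
$$X_v^0\twoheadrightarrow M_{v0}\otimes M_{v1}\xrightarrow{\ \iota_{v0}\otimes\iota_{v1}\ }X_v^1,$$
and the others are those of $X_{v0}\otimes X_{v1}$. All the groups involved are free abelian. In particular $\iota_{v0}\otimes\iota_{v1}$ is injective, and so $H^0(X_v)=M_v$.

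Let $j\geq1$, and suppose that $H^i(X_v)=0$ for all $v$ and all $0<i<j$. By the K\"unneth formula, $X_{v0}\otimes X_{v1}$ has cohomology $M_{v0}\otimes M_{v1}$ in degree $0$ and none in degrees $0<i<j$. Indeed, every Tor term in this range has an argument that is zero or free. Hence $H^i(X_v)=0$ for $0<i\leq j$. By induction we obtain an exact sequence
\begin{equation}\label{virtual}
0\to\Z G\to L_\emptyset\to X_\emptyset^0\to X_\emptyset^1\to\cdots.
\end{equation}

The groups $G_m=\prod_{|v|=m}A_v$ form a descending chain of subgroups of finite index in $G$. The recursion shows that any finite portion of \eqref{virtual} is a complex of countably generated free $\Z G_m$-modules once $m$ is large. For a term $W$ of \eqref{virtual} put
$$\widehat W=\{f\colon G\to W\mid\text{for some $m$, $f(hg)=hf(g)$ for all $h\in G_m$ and $g\in G$}\},$$
with $G$ acting by right translation. This is the ascending union of the modules $\Coind_{G_m}^GW$. Coinduction and ascending unions are exact, so the modules $\widehat W$ form an exact sequence $Y$ of $\Z G$-modules.

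For large $m$ the module $\Coind_{G_m}^GW$ is free, since the index is finite. The cokernel of its inclusion in $\Coind_{G_{m+1}}^GW$ is coinduced from the diagonal $G_m$-module
$$W\otimes\big(\Z[G_m/G_{m+1}]/\Z\sigma\big),$$
where $\sigma$ is the sum of the cosets. The second factor is free abelian, so this cokernel is free too. Hence $\widehat W$ is a countably generated free module.

For $W=\Z G$ and $W=L_\emptyset$ we may start at $m=0$. Thus $\Z G$ is a direct summand of $Y^0$, and on this summand the differential factors through $\delta$. The kernel of $D\otimes_{\Z G}\delta$ is the group of fixed elements of $D$, which completes the proof.
\end{proof}

\begin{rem}\label{thompson}
Brown and Geoghegan prove that $\mathbf F$ is of type $\mathrm{FP}_\infty$ and that $H^i(\mathbf F,\Z\mathbf F)=0$ for all $i$ \cite{BG}. Take a resolution of the trivial right module by finitely generated free modules that begins with $(\Z\mathbf F)^S\to\Z\mathbf F$. Its dual is a ghost complex for $\mathbf F$. This example is the model for Theorem \ref{ghost}.
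\end{rem}

\section{Direct products and totally acyclic complexes}

We now make a ghost complex totally acyclic by tensoring it with a complex over a commuting group. The first way of doing this uses Lemma \ref{rays} again and takes place inside a finitely generated group.

\begin{thm}\label{dt}
Let $k$ be a non-zero commutative ring, and let $G$ be a finitely generated multilateral group, a finitely generated branch group or $\mathbf F$. Then there is a countably generated Gorenstein projective $kG$-module $M$ that is not cofibrant. Moreover, the restriction of $M$ to some subgroup is neither Gorenstein projective nor Gorenstein flat.
\end{thm}

\begin{proof}
The group $G$ contains a restricted direct product
$$\Gamma=H\times B_1\times B_2\times\cdots$$
in which $H$ has a ghost complex $Y$ and each $B_i$ is infinite and finitely generated. If $G$ splits indefinitely, take $H=A_0$ and $B_i=A_{1^i0}$. For $\mathbf F$ take copies of $\mathbf F$ supported on disjoint dyadic intervals.

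Let $C_i$ be the cellular chain complex of a Cayley graph of $B_i$, with finite generating set $S_i$. Put $K_n=C_1\otimes\dots\otimes C_n$, and let $K$ be the union of the $K_n$ under the inclusions given by the identity vertices. Then $T=k\otimes K\otimes Y$ is an acyclic complex of countably generated free $k\Gamma$-modules.

We claim that $T$ is totally acyclic. Let $Q$ be a free $k\Gamma$-module, and set
$$R_n=k[H\times B_1\times\dots\times B_n],\qquad W_n=\Hom_{R_n}(k\otimes K_n\otimes Y,Q).$$
Then $\Hom_{k\Gamma}(T,Q)$ is the inverse limit of the $W_n$. The complex $W_{n+1}$ is the total complex of the chain map $W_n\to W_n^{S_{n+1}}$ induced by
$$Q\to Q^{S_{n+1}},\qquad q\mapsto((s-1)q)_{s\in S_{n+1}},$$
and the restriction $W_{n+1}\to W_n$ is the projection onto its source.

We can write $Q=\Z B_{n+1}\otimes Q'$ with $R_n$ acting on $Q'$. By Lemma \ref{rays} the displayed map has an $R_n$-linear left inverse. So $W_n\to W_n^{S_{n+1}}$ is injective on cohomology, and $W_{n+1}\to W_n$ is zero on cohomology. The claim follows from (L2).

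Projective $kG$-modules are projective over $k\Gamma$, so $kG\otimes_{k\Gamma}T$ is totally acyclic as well. The base vertex and the augmentation make $\Z$ a direct summand of $K$ as a complex of abelian groups. Hence $k\otimes Y$ is a direct summand of $kG\otimes_{k\Gamma}T$ over $kH$. Put $Z=\coker(Y^0\to Y^1)$. Taking the cokernel in the corresponding degree, we get a countably generated Gorenstein projective $kG$-module $M$ that has $k\otimes Z$ as a $kH$-summand.

The sequence $0\to Y^0\to Y^1\to Z\to0$ splits over $\Z$. Let $V$ be a $kH$-module with a non-zero fixed element. Then the exact sequence of diagonal modules
$$0\to V\otimes Y^0\to V\otimes Y^1\to V\otimes Z\to0$$
does not split over $kH$, because its first map is not injective on coinvariants.

With $V=B(G,k)$ this shows that $M\otimes_kB(G,k)$ is not projective over $kH$, so $M$ is not cofibrant. With $V=k$ it gives $\Ext^1_{kH}(M,k\otimes Y^0)\neq0$. Finally, if $D$ is an injective right $kH$-module containing the trivial module $k$, then $\Tor_1^{kH}(D,k\otimes Z)\neq0$ by the definition of a ghost complex. So $M$ is neither Gorenstein projective nor Gorenstein flat over $kH$.
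\end{proof}

The case $k=\Z$ refutes Conjecture \ref{dtconj}. It fails for the amenable group $\GG$, and for $\mathbf F$, which is torsion-free and finitely presented.

For Question \ref{holmq} the commuting group will be locally finite, and its cardinality takes over the role of the rays. Vanishing results of the following kind go back to Holt \cite{holt}, see also \cite{KT}. We include a proof for the coefficients we need.

\begin{LM}\label{holtl}
Let $N$ be an abelian group with $|N|\geq\aleph_n$, and let $V$ be an abelian group. Then $H^n(N,\Z N\otimes V)=0$.
\end{LM}

\begin{proof}
Write $Q=\Z N\otimes V$. Its restriction to any subgroup is a module of the same form. We use induction on $n$. For $n=0$ the statement holds because $N$ is infinite.

Let $n\geq1$ and let $f\colon N^n\to Q$ be a cocycle. Each value of $f$ involves finitely many elements of $N$. Hence $N$ is the union of a continuous well-ordered chain of subgroups $N_\alpha$ such that
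$$\aleph_{n-1}\leq|N_\alpha|<|N|\qquad\text{and}\qquad f(N_\alpha^n)\subseteq\Z N_\alpha\otimes V.$$

Fix $\alpha$, choose $g\in N\setminus N_\alpha$, and let $\pi\colon Q\to Q$ be the coordinate projection onto $\Z N_\alpha\otimes V$. It is $N_\alpha$-linear. Since $g$ is central, $f$ and $gf$ are cohomologous. On $N_\alpha$ we have $\pi f=f$ and $\pi(gf)=0$. So the restriction of $f$ to $N_\alpha$ is a coboundary.

We choose cochains $b_\alpha\colon N_\alpha^{n-1}\to Q$ with $db_\alpha=f|_{N_\alpha}$, each extending the earlier ones. At limit ordinals we take unions. Given $b_\alpha$, let $b$ be any cochain on $N_{\alpha+1}$ with $db=f|_{N_{\alpha+1}}$. By the induction hypothesis $b|_{N_\alpha}-b_\alpha=dc$ for some cochain $c$ on $N_\alpha$, where $c=0$ if $n=1$. Extend $c$ to $N_{\alpha+1}$ and put $b_{\alpha+1}=b-dc$. The union of the $b_\alpha$ has coboundary $f$.
\end{proof}

\begin{prop}\label{product}
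Let $\Lambda$ be a ring and $Y$ an acyclic complex of free $\Lambda$-modules. Suppose that $D\otimes_\Lambda Y$ is not acyclic for some injective right module $D$. If $N$ is a periodic abelian group with $|N|\geq\aleph_\omega$, then the group ring $R=\Lambda[N]$ has a Gorenstein projective module that is not Gorenstein flat.
\end{prop}

\begin{proof}
Let $P$ be the bar resolution of $\Z$ over $\Z N$. Then $T=P\otimes Y$ is a complex of free $R$-modules. It is acyclic because $P$ is homotopy equivalent to $\Z$ over $\Z$.

Let $Q=\Z N\otimes Q'$ be a free $R$-module, where $Q'$ is free over $\Lambda$. We show that $\Hom_R(P\otimes Y',Q)$ is acyclic for every complex $Y'$ of free $\Lambda$-modules. Fix a basis of $Y'$. Each basis element lies in a subcomplex that is spanned by finitely many basis elements in each degree. So $Y'$ is the union of a continuous chain of subcomplexes spanned by basis elements, whose successive quotients have finite rank in each degree. By (L1) we may assume that $Y'$ has finite rank in each degree. Then
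$$\Hom_R(P\otimes Y',Q)\cong\Hom_{\Z N}(P,\Z N\otimes W),\qquad W=\Hom_\Lambda(Y',Q').$$

The functor $\Hom_{\Z N}(P,\Z N\otimes-)$ preserves quasi-isomorphisms. Any complex of abelian groups is joined by quasi-isomorphisms to its cohomology, taken with zero differential. So the complex above has the cohomology of a product of shifts of the complexes $\Hom_{\Z N}(P,\Z N\otimes H^j(W))$. These are acyclic by Lemma \ref{holtl}. Taking $Y'=Y$, we see that $T$ is totally acyclic.

Now let $D'=\Hom_\Lambda(R,D)$, the module of all functions $N\to D$. It is an injective right $R$-module. For a finite subgroup $E$ of $N$, let $P(E)$ be its bar resolution. Since $N$ is locally finite,
$$D'\otimes_RT=\varinjlim_E\big(D'\otimes_{\Z E}P(E)\big)\otimes_\Lambda Y.$$
There are maps of complexes of right $\Lambda$-modules
$$D\to D'\otimes_{\Z E}P(E)\to D.$$
The first includes $D$ in degree $0$ as the functions supported at the identity. The second sums a function over $E$. Their composite is the identity, and the first is compatible with enlarging $E$.

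Tensoring with $Y$ and passing to the direct limit, we find that the homology of $D\otimes_\Lambda Y$ embeds in that of $D'\otimes_RT$. Choose $i$ with $H_i(D'\otimes_RT)\neq0$. The Gorenstein projective module $M=\coker(T_i\to T_{i-1})$ has $\Tor_1^R(D',M)\neq0$, so it is not Gorenstein flat.
\end{proof}

\begin{thm}\label{counter}
Let $k$ be a non-zero commutative ring. Let $G$ contain a finitely generated multilateral group, a finitely generated branch group or $\mathbf F$, and let $N$ be a periodic abelian group of cardinality $\aleph_\omega$. Then some Gorenstein projective $k[G\times N]$-module is not Gorenstein flat.
\end{thm}

\begin{proof}
By Lemma \ref{splits}, Theorem \ref{ghost} and Remark \ref{thompson}, $G$ has a ghost complex $Y$. Apply Proposition \ref{product} to $\Lambda=kG$, the complex $k\otimes Y$, and an injective right module containing the trivial module $k$.
\end{proof}

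\begin{rem}\label{coherent}
If one does not insist on an integral group ring, Proposition \ref{product} has a simpler input, of the kind studied in \cite{IK}. Let $\Lambda=\mathbb Q[x,y]/(x,y)^2$, with maximal ideal $\mathfrak m$, and let $V=\mathbb Q^{(\omega)}$. Repeating the map
$$\Lambda\otimes V\twoheadrightarrow V\cong\mathfrak m\otimes V\subseteq\Lambda\otimes V$$
gives an acyclic complex of free modules with cokernels $V$. The injective module $D=\Hom_{\mathbb Q}(\Lambda,\mathbb Q)$ is finitely generated and not free, so $\Tor_1^\Lambda(D,V)\neq0$. Thus $\Lambda[N]$ is a commutative counterexample of cardinality $\aleph_\omega$. It is coherent, being a directed union of artinian subrings over which it is free.
\end{rem}

\section{Derived limits and rings of cardinality less than $\aleph_\omega$}

We now show that $\aleph_\omega$ cannot be lowered. When $|N|=\aleph_n$, the cohomology in Lemma \ref{holtl} survives in a single degree. We shall see that it supplies algebraically compact modules with finite resolutions by summands of products of free modules.

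The proof of the first lemma adapts the stationary set argument of Eklof and Fuchs \cite{EF}. A \emph{club} is a closed unbounded set.

\begin{LM}\label{prozero}
Let $X$ be an inverse system of abelian groups over a directed set $J$ with $|J|\leq\aleph_n$. If $\Lim_J^qX^{(I)}=0$ for every $q\geq0$ and every set $I$, then $X$ is pro-zero.
\end{LM}

\begin{proof}
For $n=0$ we pass to a cofinal sequence. It is Mittag-Leffler by Theorem~\ref{ml} and has zero limit, so it is pro-zero.

Let $n\geq1$ and $|J|=\aleph_n$, and assume the result for $n-1$. Suppose that for some $i\in J$ none of the maps $X_j\to X_i$ is zero. Write $J$ as the union of a continuous chain of directed subsets $J_\alpha$, $\alpha<\omega_n$, each containing $i$ and of cardinality at most $\aleph_{n-1}$. Let $\Sigma_q$ be the set of $\alpha$ such that $\Lim^q_{J_\alpha}X^{(I)}\neq0$ for some $I$.

By the induction hypothesis the sets $\Sigma_q$ cover $\omega_n$, and by Theorem \ref{goblot} they are empty for $q>n$. Let $q$ be the largest integer for which $\Sigma_q$ is stationary. After passing to a club and reindexing, we may assume that $\Sigma_{q+1}$ is empty.

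We work with Roos cochains. Call $\alpha$ \emph{bad} if, for some $I$ and some $\beta>\alpha$, there is a $q$-cocycle on $J_\alpha$ with values in $X^{(I)}$ that does not extend to a cocycle on $J_\beta$.

Suppose that some club contains no bad ordinal. It contains some $\alpha\in\Sigma_q$. A cocycle on $J_\alpha$ that is not a coboundary then extends step by step along the club, with unions at limits, to a cocycle on $J$. This contradicts $\Lim^q_JX^{(I)}=0$. So the bad ordinals form a stationary set. After passing to a club again, we may take $\beta=\alpha+1$ for every bad $\alpha$.

For bad $\alpha$ choose a cocycle $z_\alpha$ on $J_\alpha$, with values in $X^{(I_\alpha)}$, that does not extend to a cocycle on $J_{\alpha+1}$. For other $\alpha$ put $I_\alpha=\emptyset$ and $z_\alpha=0$. Take the sets $I_\alpha$ to be disjoint, and write $I_{<\alpha}=\bigcup_{\beta<\alpha}I_\beta$.

We define $(q+1)$-cocycles $w_\alpha$ on $J_\alpha$ with values in $X^{(I_{<\alpha})}$, each extending the earlier ones. Start with $w_0=0$ and take unions at limits. Since $\Sigma_{q+1}$ is empty, $w_\alpha=db_\alpha$ for a cochain $b_\alpha$ with values in $X^{(I_{<\alpha})}$. Put
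$$w_{\alpha+1}=d(\tilde b_\alpha+\tilde z_\alpha),$$
where the tilde denotes extension by zero to $J_{\alpha+1}$.

By hypothesis the union of the $w_\alpha$ equals $dc$ for some cochain $c$ on $J$. Each value of $c$ has finitely many non-zero coordinates, and $\omega_n$ is regular and uncountable. So for all $\alpha$ in a club, the restriction of $c$ to $J_\alpha$ has values in $X^{(I_{<\alpha})}$.

Choose a bad $\alpha$ in this club, and let $c'$ be the $I_\alpha$-component of the restriction of $c$ to $J_{\alpha+1}$. Then $dc'=d\tilde z_\alpha$, and $c'$ vanishes on $J_\alpha$. Hence $\tilde z_\alpha-c'$ is a cocycle on $J_{\alpha+1}$ extending $z_\alpha$, a contradiction.
\end{proof}

\begin{prop}\label{functor}
For each $n\geq0$ there is an exact additive functor $\Phi$ from abelian groups to abelian groups with the following properties.
\begin{enumerate}[(i)]
\item There is a natural exact sequence
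$$0\to C^0(V)\to\dots\to C^{n+1}(V)\to\Phi(V)\to0$$
in which each $C^p(V)$ is naturally a direct summand of a product of direct sums of copies of $V$.
\item If $X$ is an inverse system over a directed set $J$ with $|J|\leq\aleph_n$, then $\Lim_J^p\Phi(X)=0$ for $p>0$.
\item If moreover $\Lim_J\Phi(X^{(I)})=0$ for every set $I$, then $X$ is pro-zero.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N$ be an elementary abelian $2$-group of cardinality $\aleph_n$, and let $\mathcal E$ be the directed set of its finite subgroups. For $E\in\mathcal E$ let $O_E$ be the group of $E$-fixed elements of $\Z N$. These form an inverse system $O$ of non-zero free abelian groups and split injections.

The module $\Z N\otimes V$ is coinduced over each $E\in\mathcal E$, with fixed points $O_E\otimes V$. So the spectral sequence of the directed union $N=\bigcup E$ collapses to
$$\Lim^q_{\mathcal E}(O\otimes V)\cong H^q(N,\Z N\otimes V).$$
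These groups vanish for $q\leq n$ by Lemma \ref{holtl}, and for $q>n+1$ by Theorem \ref{goblot}. Therefore the functor
$$\Phi(V)=\Lim_{\mathcal E}^{n+1}(O\otimes V)$$
is exact.

By Theorem \ref{goblot} the constant system $\Z$ over $\mathcal E$ has a projective resolution $P_*$ of length $n+1$. Put $C^p(V)=\Hom(P_p,O\otimes V)$. A projective system is a summand of a direct sum of representable ones, so $C^p(V)$ is naturally a summand of a product of groups $O_E\otimes V$. This proves (i).

The spectral sequence of the iterated limit gives, for all $q$,
$$\Lim^q_{\mathcal E\times J}(O\otimes X)\cong\Lim_J^{q-n-1}\Phi(X).$$
As $|\mathcal E\times J|\leq\aleph_n$, Theorem \ref{goblot} implies (ii). Under the hypothesis of (iii), all derived limits of $(O\otimes X)^{(I)}$ vanish for all $I$. By Lemma \ref{prozero} the system $O\otimes X$ is pro-zero. The maps of $O$ are split injections of non-zero free groups, so $X$ is pro-zero.
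\end{proof}

\begin{thm}\label{small}
Let $R$ be a ring with $|R|<\aleph_\omega$. Let $T$ be a complex of projective $R$-modules such that $\Hom_R(T,Q)$ is acyclic for every free module $Q$. Then $D\otimes_RT$ is acyclic for every injective right module $D$. In particular, every Gorenstein projective $R$-module is Gorenstein flat.
\end{thm}

\begin{proof}
By adding a contractible complex we may assume that the terms of $T$ are free, with chosen bases. It is enough to prove exactness in degree $0$. Choose $n$ with $|R|\leq\aleph_n$, and let $\Phi$ be as in Proposition \ref{functor}.

For a set $I$ put $U=\Phi(R^{(I)})$. This is an $R$-module by functoriality. The class of modules $V$ for which $\Hom_R(T,V)$ is acyclic is closed under products, direct summands and cokernels of injections. By Proposition \ref{functor}(i), $\Hom_R(T,U)$ is acyclic.

Since $\Phi$ is exact, for each pp-formula $\varphi$ we have
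\begin{equation}\label{pp}
\varphi(U)=\Phi\big(\varphi(R)^{(I)}\big).
\end{equation}
We claim that $U$ is algebraically compact. Consider a family of cosets of subgroups $\varphi(U)\leq U$ with the finite intersection property. We may assume that the formulas occurring are closed under conjunction. There are at most $\aleph_n$ pp-formulas, so the corresponding subgroups $\varphi(R)$ form a directed set of cardinality at most $\aleph_n$.

The family defines an element of $\Lim U/\varphi(U)$. By \eqref{pp} and Proposition \ref{functor}(ii) we have $\Lim^1\varphi(U)=0$, so this element lifts to $U$. The claim follows from Theorem~\ref{compact}.

Let $z=\sum_{b\in S}y_b\otimes b$ be a cycle in $D\otimes_RT_0$, where $S$ is a finite set of basis elements. For a module $V$ and a finite set $\Delta$ of basis elements of $T_1$, define subgroups of $V^S$ by
\begin{align*}
\varphi_\Delta(V)&=\{f|_S: f\in\Hom_R(T_0,V),\ f(de)=0\text{ for all }e\in\Delta\},\\
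\psi(V)&=\{(g\circ d)|_S: g\in\Hom_R(T_{-1},V)\}.
\end{align*}
Only finitely many basis elements are involved in each condition, so both are given by pp-formulas. The groups $\varphi_\Delta(V)$ contain $\psi(V)$ and decrease as $\Delta$ grows.

Suppose that $u\in U^S$ lies in every $\varphi_\Delta(U)$. Then the system of equations $f\circ d=0$, $f|_S=u$ is finitely solvable in $U$, and hence has a solution $f\colon T_0\to U$. As $\Hom_R(T,U)$ is acyclic, $f=g\circ d$ for some $g$. Therefore
\begin{equation}\label{meet}
\bigcap_\Delta\varphi_\Delta(U)=\psi(U).
\end{equation}

Let $X$ be the inverse system formed by the distinct groups $\varphi_\Delta(R)/\psi(R)$ and their inclusions. Its index set is directed and has cardinality at most $\aleph_n$. By \eqref{pp} and \eqref{meet}, $\Lim\Phi(X^{(I)})=0$. The set $I$ was arbitrary, so $X$ is pro-zero by Proposition \ref{functor}(iii). Its maps are injective, and hence $\varphi_\Delta(R)=\psi(R)$ for some $\Delta$.

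For this $\Delta$ consider the maps of right modules
\begin{align*}
\theta&\colon\Hom_R(T_0,R)\to D,& f&\mapsto\sum_{b\in S}y_bf(b),\\
\tau&\colon\Hom_R(T_0,R)\to R^\Delta,& f&\mapsto(f(de))_{e\in\Delta}.
\end{align*}
If $\tau(f)=0$, then $f$ agrees on $S$ with some $g\circ d$, and so $\theta(f)=(1\otimes g)(dz)=0$. Since $D$ is injective, $\theta$ factors through $\tau$. Thus there are $x_e\in D$ such that
$$\sum_{b\in S}y_bf(b)=\sum_{e\in\Delta}x_ef(de)\qquad\text{for all }f.$$
Letting $f$ run over the coordinate functionals of $T_0$ gives $z=d\big(\sum_{e\in\Delta}x_e\otimes e\big)$, as required.
\end{proof}

\begin{cor}\label{sharp}
The least cardinality of a ring with a Gorenstein projective module that is not Gorenstein flat is $\aleph_\omega$. The same holds among integral group rings, and among commutative coherent rings.
\end{cor}

\begin{proof}
The lower bound is Theorem \ref{small}. Let $N$ be an elementary abelian $2$-group of cardinality $\aleph_\omega$. The bound is attained by $\Z[\GG\times N]$, by Theorem \ref{counter}, and by the ring of Remark \ref{coherent}.
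\end{proof}

\begin{cor}
Let $G$ be $\GG$ or $\mathbf F$. Every Gorenstein projective $\Z G$-module is Gorenstein flat, but neither property is preserved by restriction to subgroups.
\end{cor}

\begin{proof}
The ring $\Z G$ is countable, so Theorem \ref{small} applies. In particular the module of Theorem \ref{dt} has both properties, and one of its restrictions has neither.
\end{proof}

The complexes in the proof of Theorem \ref{dt} have infinite rank in every degree, and our method leaves the following case undecided.

\begin{question}
Is every Gorenstein projective $\Z G$-module of type $\mathrm{FP}_\infty$ cofibrant?
\end{question}

\end{document}
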